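\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Hybrid bounds for $GL(n)\times GL(m)$ $L$-functions]
{Hybrid bounds for $GL(n)\times GL(m)$ $L$-functions with a saving independent of the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
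Fix a Hecke--Maass cusp form $\pi$ for $SL(n,\Z)$ and a prime $p$. Let $\sigma$ be a cuspidal representation of $GL(m)$ of analytic conductor $C$, whose component at $p$ is induced from characters of conductor $q\geq C^{5/(3n-1)}$. Nothing is assumed about $\sigma$ at any other place, finite or infinite. We prove that
$$
L\left(\tfrac12,\pi\times\sigma\right)\ll_{\pi,p,\eps}C^{n/4-\theta_n+\eps},
$$
where $\theta_n=1/16$ for odd $n$ and $\theta_n=1/16-O(n^{-2})$ for even $n$. In particular this gives hybrid bounds for twists by Dirichlet characters in every rank.
\end{abstract}

\keywords{Hybrid bounds, Rankin--Selberg $L$-functions, twists, depth aspect}
\subjclass[2020]{11F66, 11F70, 11M41}
\maketitle
\tableofcontents

\section{Introduction}

Let $n>m\geq1$. Let $\pi$ be the automorphic representation generated by a Hecke--Maass cusp form for $SL(n,\Z)$, and let $\sigma$ be a unitary cuspidal representation of $GL_m(\A_\Q)$. Write $C=MC_\infty$ for the analytic conductor of $\sigma$, where $M$ is the arithmetic conductor. The Rankin--Selberg $L$-function
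$$
L(s,\pi\times\sigma)=\sum_{r=1}^\infty\lambda(r)r^{-s}
$$
is entire, and for fixed $\pi$ its convexity bound at $s=1/2$ is $C^{n/4+\eps}$. The case $m=1$, $\sigma=\chi|\cdot|^{it}$ is the hybrid problem for $L(1/2+it,\pi\otimes\chi)$.

For $n=3$, the convexity bound was first broken for self-dual $\pi$, by Li \cite{Li1} and Blomer \cite{Bl}, and in the hybrid aspect by Huang \cite{Hu}. Munshi \cite{Mu2,Mu3,Mu4} removed self-duality. His bound in the $t$-aspect reads
\begin{equation}\label{munshi}
L\left(\tfrac12+it,\pi\right)\ll_{\pi,\eps}(1+|t|)^{3/4-1/16+\eps},
\end{equation}
and the saving is now $1/8$ \cite{ALM}. Our starting point is the paper of Sun \cite{S}. She obtained the bound $(M|t|)^{3/4-\delta+\eps}$, for $\delta<1/52$, when $M$ is a product of two primes, one of which is a suitable power of $M|t|$. Lin \cite{Lin} later obtained the hybrid saving $1/36$ for prime $M$. For powers of a fixed prime, Sun and Zhao \cite{SZ} saved $3/40$ (see also \cite{WZ}).

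For general $n$, subconvexity is due to Nelson \cite{N} in the $t$-aspect and to Hu and Nelson \cite{HN2} for characters of square conductor. Convolutions of ranks $n+1$ and $n$ are treated by Marshall \cite{Mar}, Hu and Nelson \cite{HN1} and Yang \cite{Y}. These papers use amplification. The savings they give tend to zero as $n$ grows, and they need nearly all of the conductor to come from places where the local parameters have uniform size.

In this paper we obtain essentially the saving of \eqref{munshi} in every rank. We impose a condition at one prime only, and that prime may carry a small part of the conductor. Put
\begin{equation}\label{theta}
\theta_n=\frac1{16}\quad(n\text{ odd}),\qquad
\theta_n=\frac1{16}\left(1-\frac1{(n-1)(3n-1)}\right)\quad(n\text{ even}).
\end{equation}

\begin{theorem}\label{T1}
Let $p$ be a prime and $q>1$ a power of $p$. Suppose that $\sigma_p$ is a principal series induced from $m$ characters of conductor $q$, and that $q\gg C^{5/(3n-1)}$. Then
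$$
L\left(\tfrac12,\pi\times\sigma\right)\ll C^{n/4-\theta_n+\eps}.
$$
The implied constant depends only on $\pi$, $p$, $\eps$ and the constant in the hypothesis.
\end{theorem}

The choice $\sigma=\pi'\otimes\chi|\cdot|^{it}$ gives the following hybrid bound.

\begin{theorem}\label{T2}
Let $\pi'$ be a Hecke--Maass cusp form for $SL(m,\Z)$, with $\pi'=1$ if $m=1$. Let $\chi$ be primitive modulo $M_1M_2$, where $M_1>1$ is a power of $p$ and $p\nmid M_2$. If $M_1\geq(M_1M_2(1+|t|))^{5m/(3n-1)}$, then
$$
L\left(\tfrac12+it,\pi\times\pi'\otimes\chi\right)\ll_{\pi,\pi',p,\eps}
\big(M_1M_2(1+|t|)\big)^{mn/4-m\theta_n+\eps}.
$$
\end{theorem}

\begin{remark}
In Theorem \ref{T1} the level of $\sigma$ away from $p$ and its archimedean parameters are arbitrary, and the saving is a power of the whole conductor. For example, let $n$ be odd and $m=1$. Then
$$
L\left(\tfrac12+it,\pi\otimes\chi\right)\ll(M(1+|t|))^{n/4-1/16+\eps}
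$$
as soon as the $p$-part of $M$ exceeds $(M(1+|t|))^{5/(3n-1)}$.
\end{remark}

\begin{remark}
We do not settle the subconvexity problem for all $\sigma$. The hypothesis at $p$ is essential to our proof. It excludes prime moduli, and for large $q$ it forces $5m\leq3n-1$. For $n\leq3$ and prime power moduli, better exponents are known \cite{BM,SZ}.
\end{remark}

We now reduce Theorem \ref{T1} to an estimate for the sums
$$
\cS(N)=\sum_{r=1}^\infty\lambda(r)U\left(\frac rN\right).
$$
Here $U\in C_c^\infty(0,\infty)$ is a function depending only on $\pi$ and $m$, defined in \eqref{defU}, whose Mellin transform satisfies $\widetilde U(1/2)\neq0$. Lemma \ref{AFE} below gives
\begin{equation}\label{afe}
L\left(\tfrac12,\pi\times\sigma\right)\ll1+C^\eps\sup_{N\leq C^{n/2+\eps}}\frac{|\cS(N)|}{\sqrt N}.
\end{equation}
The trivial bound is $\cS(N)\ll NC^\eps$, and we improve it as follows.

\begin{proposition}\label{P1}
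Let $Q$ and $D$ be powers of $p$ with $1<Q\leq D$ and $Q^2D^3\mid q$. Put
\begin{equation}\label{param}
E=QD,\qquad\Delta=QD^2,\qquad Y=\Delta^{n(n-1)/2},\qquad N=X^nY.
\end{equation}
If $Q\ll X\ll QC^\eps$ and $C/(X\Delta^{n-1})\ll D$, then
$$
\cS(N)\ll NC^\eps Q^{-(3n-1)\theta_n}.
$$
\end{proposition}

Given $N\leq C^{n/2+\eps}$, set
$$
z=\max\{1,CN^{-2/n}\},\qquad Q_0=(Cz^{1-2n})^{1/(3n-1)},\qquad D_0=zQ_0 .
$$
Then $C=Q_0D_0(Q_0D_0^2)^{n-1}$ and $Q_0^2D_0^3=(C^5z^{2-n})^{1/(3n-1)}\ll q$. If $Q_0$ is large, Proposition \ref{P1} applies with suitable $Q\asymp Q_0$ and $D\asymp D_0$, because $X^2=N^{2/n}\Delta^{1-n}$. If $Q_0\ll1$ we use the trivial bound. In both cases
$$
\frac{\cS(N)}{\sqrt N}\ll C^\eps\sqrt N\,Q_0^{-(3n-1)\theta_n}
\ll C^{n/4-\theta_n+\eps}z^{(2n-1)\theta_n-n/4}\ll C^{n/4-\theta_n+\eps}.
$$
So Theorem \ref{T1} follows from Proposition \ref{P1} and \eqref{afe}.

The proof of Proposition \ref{P1} uses neither the circle method nor an amplifier. In Section 3 we write $\cS(N)$ as the inner product of a vector in $\pi$ with a Poincar\'e series on $GL(n)$ built from the coefficients of $\sigma$. Since $\sigma$ has smaller rank, one Poisson summation shows that this series lives on lattices having a short dual vector in a prescribed class modulo $E$ (Section 4). In Section 5 an uncertainty principle in a finite Heisenberg group shows that the vector in $\pi$ has little mass on that set.

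\begin{remark}
Several ingredients are borrowed. Poincar\'e series of this shape occur in the converse theorem \cite{CPS}. The vectors of Section 2.2 go back to Howe and Rodier \cite{Ro}, and their decomposition under congruence subgroups is the $p$-adic orbit method of \cite{NV,HN1,HN2}. Summing $|\varphi(g)|^2$ over a basis of a $K$-stable space is an idea of Bernstein and Reznikov \cite{BR}. The use of the Capelli element in the Kirillov model follows Nelson \cite{N}, and Lemma \ref{local}(c) is close to the analytic newvector theory of Jana and Nelson \cite{JN}.
\end{remark}

\noindent{\bf Notation.}
Implied constants may depend on $\pi$, $p$ and $\eps$, and $\eps>0$ may change from line to line. The letter $\ell$ denotes a prime other than $p$. We write $e_i$ for the standard row vectors and $e_i^t$ for the columns. In $G_d=GL_d$, let $\cN_d$ be the upper unipotent subgroup and $P_d$ the subgroup with last row $e_d$. Smaller general linear groups are embedded in the upper left corner. Put $K_d=G_d(\Z_p)$, and let $K_d(a)$ be its principal congruence subgroup of level $a$. We omit the index $d$ when $d=n$. The standard character of $\A/\Q$ is $\psi$, and $\psi(u)=\psi(\sum u_{i,i+1})$ for a matrix $u$. At finite places, Haar measures give volume one to the integral points.

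\section{Rankin--Selberg estimates and Howe vectors}

\noindent{\bf 2.1. Whittaker functions and Rankin--Selberg estimates.}
Consider the $\psi$-Whittaker model of an irreducible unitary generic representation of $G_d(\Q_v)$. Restriction to $P_d$ is injective, and its image contains $C_c^\infty(\cN_d\bs P_d,\psi)$. The norm
$$
\|W\|^2=\int_{\cN_{d-1}\bs G_{d-1}}|W(h)|^2\dd h
$$
is $G_d$-invariant. For these facts see \cite{Be,Ba,J,K}. If $g_y$ denotes any matrix with last row $y$, then, up to a constant,
\begin{equation}\label{meas}
\int_{\cN_d\bs G_d}F(g)|\det g|\dd g=\int_{\Q_v^d}\int_{\cN_{d-1}\bs G_{d-1}}F(hg_y)\dd h\dd y .
\end{equation}

Fix a nonzero smooth $V\geq0$ supported in $[1/2,2]$, and write $\mathrm{d}^*g=V(|\det g|)\dd g$ on $G(\A)$. Suppose that $f(ug)=\psi(u)f(g)$ for $u\in\cN(\A)$, and that $B(g)=\sum_{\gamma\in\cN(\Q)\bs P(\Q)}f(\gamma g)$ converges absolutely and locally uniformly. Parseval's identity, applied to one column at a time, gives for $\Phi\geq0$
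\begin{equation}\label{parseval}
\int_{P(\Q)\bs G(\A)}|B(g)|^2\Phi(e_ng)\dd^*g=\int_{\cN(\A)\bs G(\A)}|f(g)|^2\Phi(e_ng)\dd^*g .
\end{equation}

Let $A_\sigma(\ell)$ be the $m$-tuple of parameters of $L(s,\sigma_\ell)$, padded with zeros, and let $s_\mu$ be the Schur polynomial of a partition $\mu$. Define a multiplicative function on the integers prime to $p$ by $c_\sigma(\ell^k)=\sum_{|\mu|=k}|s_\mu(A_\sigma(\ell))|^2$, and define $A_\pi$, $c_\pi$ likewise. For all $x>0$ we have
\begin{equation}\label{RS}
\sum_{r\leq x}c_\pi(r)\ll x,\qquad\sum_{r\leq x}c_\sigma(r)\ll xC^\eps .
\end{equation}
Indeed, for $(r,M)=1$ the $c_\sigma(r)$ are coefficients of $L(s,\sigma\times\widetilde\sigma)$. For these the estimate follows from Li's bound at the edge of the critical strip \cite{Li2}, together with a contour shift when $x$ exceeds a large power of $C$. The Euler factors at $\ell\mid M$ contribute $O(C^\eps)$ at $s=1$, since the entries of $A_\sigma(\ell)$ are at most $\ell^{1/2-1/(m^2+1)}$ in size \cite{MS}.

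The Euler factor of $L(s,\pi\times\sigma)$ at $p$ is $1$, and Cauchy's identity gives
\begin{equation}\label{cauchy}
\lambda(\ell^k)=\sum_{|\mu|=k}s_\mu(A_\pi(\ell))s_\mu(A_\sigma(\ell)).
\end{equation}
Thus $|\lambda(r)|^2\leq c_\pi(r)c_\sigma(r)$, which proves the trivial bound for $\cS(N)$.

Fix $W_\infty$ in the Whittaker model of $\pi_\infty$ with $W_\infty(1)=1$. For $Z$ in the Whittaker model of $\pi_p$, let $\varphi_Z\in\pi$ have Whittaker function $W_\infty Z\prod_\ell W_\ell$, where $W_\ell$ is spherical and $W_\ell(1)=1$. Then $\int_{G(\Q)\bs G(\A)}|\varphi_Z|^2\dd^*g$ is a constant multiple of $\|Z\|^2$.

To $g=g_\infty g_{\rm fin}\in G(\A)$ we attach the lattice
$$
\Lambda_g=\{vg_\infty:v\in\Q^n,\ vg_{\rm fin}\in\widehat\Z^n\}.
$$
It has covolume $|\det g|$, and its dual is $\Lambda_g^*=\{g_\infty^{-1}w:w\in\Q^n,\ g_{\rm fin}^{-1}w\in\widehat\Z^n\}$.

\begin{lemma}\label{cusp}
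For all $Z$ and all $x>0$,
$$
\int_{G(\Q)\bs G(\A)}|\varphi_Z(g)|^2\,\#\{y\in\Lambda_g:0<|y|\leq x\}\dd^*g\ll x^n\|Z\|^2 .
$$
The same holds with $\Lambda_g^*$ in place of $\Lambda_g$.
\end{lemma}

\begin{proof}
Unfold to $P(\Q)\bs G(\A)$ and apply \eqref{parseval} to the Whittaker expansion of $\varphi_Z$, with $\Phi$ the indicator function of $\{|y|\leq x\}\times\widehat\Z^n$. By \eqref{RS}, the primes $\ell$ contribute
$$
\sum_rc_\pi(r)V\left(\frac{|\det g_\infty||\det g_p|_p}{r}\right)\ll|\det g_\infty||\det g_p|_p .
$$
By \eqref{meas}, the remaining integrals at $\infty$ and $p$ are $\ll x^n\|W_\infty\|^2$ and $\ll\|Z\|^2$. For the dual lattice, argue in the same way with the form $\varphi_Z((g^t)^{-1})$ in $\widetilde\pi$.
\end{proof}

\noindent{\bf 2.2. Howe vectors.}
Let $a>1$ be a power of $p$. Let $I_d(a)$ be the group of $k\in K_d$ that are upper unipotent modulo $a$, with its character $\psi_a(k)=\psi(a^{-1}\sum k_{i,i+1})$. Put
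$$
\bd_a=\mathrm{diag}(a^{d-1},\dots,a,1),\qquad J_d(a)=\bd_a^{-1}I_d(a)\bd_a .
$$
Thus $g\in J_d(a)$ means that $(g-1)_{ij}$ lies in $a^{i-j}\Z_p$ for $i<j$ and in $a^{1+i-j}\Z_p$ for $i\geq j$. The character $\psi_a$ corresponds to the character $\psi$ of $J_d(a)$.

In the next two lemmas, $\tau$ is an irreducible unitary principal series of $G_d(\Q_p)$, induced from characters $\omega_1,\dots,\omega_d$ that are trivial on $1+a\Z_p$.

\begin{lemma}\label{howe}
The Whittaker model of $\tau$ contains a function $W_a$ with $W_a(1)=1$ and $W_a(gj)=\psi(j)W_a(g)$ for $j\in J_d(a)$. Its restriction to $P_d$ is supported on $\cN_d(J_d(a)\cap P_d)$.
\end{lemma}

\begin{proof}
Let $w_0$ be the long Weyl element. Both $\psi$ and the inducing character are trivial on the lower triangular part of $J_d(a)$. So the induced model contains a $(J_d(a),\psi)$-equivariant function supported on the double coset of $w_0$, with value $1$ at $w_0$. Its Jacquet integral is $\mathrm{vol}(\cN_d\cap J_d(a))\neq0$. This gives $W_a$.

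Suppose that $W_a(h)\neq0$ with $h\in G_k$, $1\leq k<d$. Take $u\in J_d(a)$ which differs from $1$ only in the first $k$ entries of column $k+1$, and call these entries $x$. Computing $W_a(hu)$ in two ways gives $\psi(e_khx)=\psi(e_kx)$. Hence $(e_kh-e_k)_i\in a^{1+k-i}\Z_p$ for all $i$. This says that $h\in P_kJ_k(a)=\cN_kG_{k-1}J_k(a)$. Descending induction on $k$ finishes the proof.
\end{proof}

\begin{lemma}\label{chars}
Let $b^2\mid a$, and define $c_i$ modulo $b$ by $\omega_i(1+ax/b)=\psi(c_ix/b)$ for $x\in\Z_p$. Suppose that $K_d(a/b)$ acts on a nonzero vector of $\tau$ through $1+ax/b\mapsto\psi(\tr(x\xi)/b)$. Then $\xi$ is $K_d$-conjugate modulo $b$ to an upper triangular matrix with diagonal $c_1,\dots,c_d$.
\end{lemma}

\begin{proof}
Let $F$ be the vector in the induced model, and pick $k\in K_d$ with $F(k)\neq0$. Evaluating $F((1+ax/b)k)$ for upper triangular $x$ gives $\tr(xk\xi k^{-1})\equiv\sum c_ix_{ii}\bmod b$.
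\end{proof}

\noindent{\bf 2.3. The approximate functional equation.}
We need a version in which the weight is prescribed.

\begin{lemma}\label{AFE}
The estimate \eqref{afe} holds for any fixed $U\in C_c^\infty(0,\infty)$ with $\widetilde U(1/2)\neq0$.
\end{lemma}

\begin{proof}
Abbreviate $L(s)=L(s,\pi\times\sigma)$, and write the functional equation as $L(1/2-u)=\gamma(u)\overline{L(1/2+\bar u)}$. The factor $\gamma$ has at most $nm$ poles in $\mathrm{Re}\,u>0$, all with $\mathrm{Re}\,u<1/2$. Choose $\eps'\in[\eps,2\eps]$ so that the line $\mathrm{Re}\,u=\eps'$ is at distance $\gg\eps$ from every pole. On this line, and on any fixed line $\mathrm{Re}\,u=A\geq1$, Stirling's formula gives $\gamma(u)\ll C^{n\mathrm{Re}\,u}(1+|u|)^{O(1)}$. Put
$$
H(u)=\widetilde U(\tfrac12+u)\,\overline{\widetilde U(\tfrac12-\bar u)}\,\prod_j\left(1+\frac u{u_j}\right),
$$
where $u_j$ runs over the poles with $\mathrm{Re}\,u_j>\eps'$, with multiplicity. By the residue theorem,
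$$
H(0)L(\tfrac12)=\frac1{2\pi i}\int_{(1)}\Big(H(u)C^{nu/2}L(\tfrac12+u)+H(-u)\gamma(u)C^{-nu/2}\overline{L(\tfrac12+\bar u)}\Big)\frac{\mathrm{d}u}u .
$$
Insert $\widetilde U(s)L(s)=\int_0^\infty\cS(N)N^{-s-1}\dd N$ and its conjugate. For each $N$, move the contour to $\mathrm{Re}\,u=\eps'$ or to $\mathrm{Re}\,u=A$. No poles are crossed, and we get
$$
L(\tfrac12)\ll\int_0^\infty\frac{|\cS(N)|}{\sqrt N}\min\left\{\Big(\frac{C^{n/2}}N\Big)^{\eps'},\Big(\frac{C^{n/2}}N\Big)^{A}\right\}\frac{\mathrm{d}N}N .
$$
The sum $\cS(N)$ vanishes for small $N$, and the trivial bound disposes of $N>C^{n/2+\eps}$.
\end{proof}

\section{Estimating $\cS(N)$--I}

From now on we keep the notation and hypotheses of Proposition \ref{P1}. Note that
\begin{equation}\label{div}
E\mid\Delta,\qquad E\Delta\mid q,\qquad E\mid D^2,\qquad\Delta\mid D^3 .
\end{equation}
Write $I=I_n(\Delta)$, $J=J_n(\Delta)$ and $\bd=\bd_\Delta$. Let $W_\Delta$ be the vector of Lemma \ref{howe} for $\pi_p$, and put $Z_0(g)=W_\Delta(g\bd)$. The group $I$ acts on $Z_0$ through $\psi_\Delta$.

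We define a function $f=\prod_vf_v$ on $G(\A)$ with $f(ug)=\psi(u)f(g)$ for $u\in\cN(\A)$. Each $f_v$ is zero outside the $\cN$-orbits on which it is specified below.

At $\ell$, let $\delta_n$ be the modular character of the Borel subgroup. For $k\in G(\Z_\ell)$ and a partition $\mu$ with at most $m$ parts, put
$$
f_\ell(\ell^\mu k)=\delta_n(\ell^\mu)^{1/2}\,\overline{s_\mu(A_\sigma(\ell))},\qquad\ell^\mu=\mathrm{diag}(\ell^{\mu_1},\dots,\ell^{\mu_n}).
$$

At $p$, put $f_p(\bd^{-1}k)=\psi_\Delta(k)$ for $k\in I$.

For a row $y$ of length $m$ with $y_m\neq0$, let $k_y\in G_m$ have rows $e_1,\dots,e_{m-1},y$. Let $\mathcal B\subset G$ be the group of lower triangular matrices whose upper left $m\times m$ block is the identity. At $\infty$, put $f_\infty(g)=f_0(X^{-1}g)$, where
$$
f_0(hk_yb)=|\det hk_y|^{(n-m)/2}\beta_1(h)\beta_2(y)\beta_3(b)
$$
for lower triangular $h\in G_{m-1}(\R)$ and $b\in\mathcal B(\R)$. Here $\beta_1,\beta_2,\beta_3\geq0$ are fixed smooth bump functions at $1$, $e_m$, $1$. We take their supports so small that $\mathrm{Re}\,W_\infty(hk_yb)>0$ on them. Then
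\begin{equation}\label{defU}
U(x)=\int_{\cN(\R)\bs G(\R)}W_\infty(g)\overline{f_0(g)}\,V\left(\frac{|\det g|}x\right)\dd g
\end{equation}
lies in $C_c^\infty(0,\infty)$, and $\mathrm{Re}\,\widetilde U(1/2)>0$. Finally, put
$$
B(g)=\sum_{\gamma\in\cN(\Q)\bs P(\Q)}f(\gamma g),\qquad\nu=\frac{\mathrm{vol}(J)}{\mathrm{vol}(\cN\cap J)} .
$$

\begin{lemma}\label{period}
We have
$$
\int_{P(\Q)\bs G(\A)}\varphi_{Z_0}\overline B\dd^*g=\nu\,\cS(N),\qquad
\int_{P(\Q)\bs G(\A)}|B|^2\dd^*g\ll\nu NC^\eps,
$$
and $\|Z_0\|^2\asymp[K:I]\,\nu$.
\end{lemma}

\begin{proof}
The first integral unfolds to $\cN(\A)\bs G(\A)$, where the integrand has compact support. The support of $f_p$ has measure $\nu$ modulo $\cN$, and on it $Z_0\overline{f_p}=1$ and $|\det g_p|_p=Y$. By Shintani's formula and \eqref{cauchy}, the part with $\prod_\ell|\det g_\ell|_\ell=1/r$ contributes $\lambda(r)$. Since $X^nY=N$ and positive scalars act trivially in $\pi_\infty$, the real place then gives $U(r/N)$. The second estimate follows in the same way from \eqref{parseval} and \eqref{RS}.

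By Lemma \ref{howe}, $\|Z_0\|^2=\mathrm{vol}(J_{n-1}(\Delta))/\mathrm{vol}(\cN_{n-1}\cap J)$. We have $\mathrm{vol}(J_{n-1}(\Delta))\asymp Y^{-1}$, $\mathrm{vol}(\cN\cap J)=Y\mathrm{vol}(\cN_{n-1}\cap J)$ and $\mathrm{vol}(J)=[K:I]^{-1}$. The last claim follows.
\end{proof}

\section{A decomposition of the series $B(g)$}

In this section we show that $B$ is concentrated on a small set. Let $\mathcal R=\cN G_m\subset P$, let $\mathcal U$ be the unipotent radical of $\mathcal R$, and put
$$
\mathcal K=X\,\mathrm{supp}(\beta_3)\times(J\cap\mathcal B)\bd^{-1}\times\prod_\ell G(\Z_\ell).
$$
By construction $f$ is supported on $\mathcal R(\A)\mathcal K$. For $u\in\mathcal U(\A)$, $h\in G_m(\A)$ and $\kappa\in\mathcal K$ we have
\begin{equation}\label{fprime}
f(uh\kappa)=\psi(u)|\det h|^{(n-m)/2}f'(h)\beta_3(X^{-1}\kappa_\infty).
\end{equation}
Here $f'=\prod f'_v$ is left $(\cN_m,\psi)$-equivariant, and its components are as follows. The function $f'_\ell$ is defined like $f_\ell$, with $\delta_m$ in place of $\delta_n$. The function $f'_p$ is supported on $\cN_mJ_m(\Delta)$ and equals $\psi$ on $J_m(\Delta)$. Lastly $f'_\infty(hk_y)=\beta_1(h)\beta_2(y)$.

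\medskip
\noindent{\bf 4.1. Local Fourier transforms.}
For a vector-valued function $\Xi$ on rows, write $\widehat\Xi(x)=\int\Xi(y)\psi(yx)\dd y$, where $x$ is a column.

\begin{lemma}\label{local}
For each place $v$ there is a smooth compactly supported function $\Xi_v$ on $\Q_v^m$, with values in the Whittaker model of $\widetilde\sigma_v$, such that
$$
f'_v(h)=\Xi_v(e_mh)(h)\qquad(h\in G_m(\Q_v)),
$$
and with the following properties.

{\rm(a)} $\widehat\Xi_\ell$ is supported in $M^{-1}\Z_\ell^m$.

{\rm(b)} $\Xi_p(0)=0$. There is $c\in\Z_p^\times$ such that every $x$ in the support of $\widehat\Xi_p$ satisfies
$$
q^mx_1\equiv c\bmod E,\qquad q^m\Delta^{1-i}x_i\equiv0\bmod E\quad(2\leq i\leq m).
$$

{\rm(c)} $\|\partial^\alpha\Xi_\infty(y)\|\ll_\alpha C_\infty^{|\alpha|}$ for every multi-index $\alpha$.
\end{lemma}

\begin{proof}
(a) If $\ell\nmid M$, take the indicator function of $\Z_\ell^m$ times the normalized spherical vector. If $\ell\mid M$, then $A_\sigma(\ell)$ has a zero entry, so $f'_\ell(h)=0$ unless $e_mh$ is primitive. By the formula of Matringe \cite{Mat} and Miyauchi \cite{Miy}, the normalized newvector $W$ of $\widetilde\sigma_\ell$ agrees with $f'_\ell$ on $P_m$. Put $\Xi_\ell(e_mk)=\widetilde\sigma(k)^{-1}W$ for $k\in G_m(\Z_\ell)$, and $\Xi_\ell=0$ elsewhere. This function is periodic modulo $M$, which gives (a).

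(b) Let $W$ be the vector which agrees with $f'_p$ on $P_m$. Put $\Xi_p(y)=\widetilde\sigma(k_y)^{-1}W$ for $y\in e_mJ_m(\Delta)$, and $\Xi_p=0$ elsewhere. Consider the lattice of rows
$$
\mathcal L=\{t:t_i\in q^m\Delta^{1-i}E^{-1}\Z_p\ \text{ for }1\leq i\leq m\}
$$
and, for a unit $c$, its character $\phi(t)=\psi(ct_1/q^m)$. If $b\in J_m(\Delta)$ is lower triangular, then $\mathcal L(b-1)\subset\Delta\mathcal L$. Since $E\mid\Delta$, this gives
\begin{equation}\label{stab}
\mathcal Lb=\mathcal L,\qquad\phi(tb)=\phi(t).
\end{equation}
We claim that, for a suitable $c$,
\begin{equation}\label{eigen}
\widetilde\sigma(k_{e_m+t})W=\phi(t)W\qquad(t\in\mathcal L).
\end{equation}

Let $\mathcal H=\bd_q^{-1}K_m(q/E)\bd_q$ and $\mathcal H_0=\bd_q^{-1}K_m(q)\bd_q$. The quotient $\mathcal H/\mathcal H_0$ is abelian, because $E^2\mid q$. Let $\mathcal H^-$ and $J^-$ be the groups of lower triangular matrices in $\mathcal H\cap P_m$ and $J_m(\Delta)\cap P_m$. Then $\mathcal H^-\subset J^-$, because $\Delta\mid q/E$. Let $W_q$ be the vector of Lemma \ref{howe} for $\widetilde\sigma_p$, which is fixed by $\mathcal H_0$, and put
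$$
W'=\sum_{b\in\mathcal H^-/(\mathcal H^-\cap\mathcal H_0)}\widetilde\sigma(b)W_q .
$$
Comparing restrictions to $P_m$, we find that $W=\sum_{b\in J^-/\mathcal H^-}\widetilde\sigma(b)W'$.

The group $\mathcal H^-$ fixes $W'$, and $\mathcal H\cap\cN_m$ acts on $W'$ through $\psi$. Conjugating by $\bd_q$, label the characters of $\mathcal H/\mathcal H_0$ by matrices $\xi$ modulo $E$, as in Lemma \ref{chars}. Every $\xi$ occurring in $W'$ then has $e_2^t,\dots,e_m^t$ as its first $m-1$ columns. So $\xi$ is a companion matrix, and by Lemma \ref{chars} its characteristic polynomial is $\prod(z-c_i)$. Hence only one $\xi$ occurs. The $c_i$ are units, since the inducing characters have conductor exactly $q$. Thus $c=\xi_{1m}=\pm\prod c_i$ is a unit.

For $t\in\mathcal L$, the matrix $\bd_qk_{e_m+t}\bd_q^{-1}-1$ vanishes outside its last row, whose entries are
$$
q^{i-m}t_i\in(q/E)(q/\Delta)^{i-1}\Z_p .
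$$
For $i\geq2$ these lie in $q\Z_p$. So $k_{e_m+t}\in\mathcal H$, and it acts on $W'$ by $\phi(t)$. For $b\in J^-$ we have $b^{-1}k_{e_m+t}b=k_{e_m+tb}$, and \eqref{eigen} now follows from \eqref{stab}.

The set $e_mJ_m(\Delta)$ is stable under translation by $\mathcal L$, since $E\Delta^m\mid q^m$. Moreover $k_{y+t}=k_{e_m+t'}k_y$ with $t'=tk_y^{-1}$. By \eqref{stab} and \eqref{eigen} we get $\Xi_p(y+t)=\phi(t)^{-1}\Xi_p(y)$ for all $y$ and all $t\in\mathcal L$. This is equivalent to the support condition in (b).

(c) Let $W$ be the vector whose restriction to $P_m(\R)$ is given by $W(uh)=\psi(u)\beta_1(h)$, and put $\Xi_\infty(y)=\beta_2(y)\widetilde\sigma(k_y)^{-1}W$. By unitarity, it suffices to prove the following: each element of $\mathfrak g=\mathfrak{gl}_m$ acts on restrictions to $P_m$ as a differential operator of bounded order, whose coefficients and their derivatives are $O(C_\infty)$ on compact sets.

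Let $\mathfrak p$ and $\mathfrak n$ be the Lie algebras of $P_m$ and $\cN_m$, and let $\mathsf E_{ij}$ be the matrix units. For $\mathsf X\in\mathfrak g$, $g\in P_m$ and a Whittaker function $F$ we have $(\mathsf XF)(g)=((\mathrm{Ad}(g)\mathsf X)\widetilde\sigma(g)F)(1)$. So it is enough to find $\mathsf Z_j\in\mathrm U(\mathfrak p)$, of bounded order and with coefficients $O(C_\infty)$, such that
\begin{equation}\label{cap}
(\mathsf E_{mj}F)(1)=(\mathsf Z_jF)(1)\quad\text{for all }F.
\end{equation}

Let $\mathsf C_1,\dots,\mathsf C_m$ be the coefficients of the Capelli determinant, the central lift to $\mathrm U(\mathfrak g)$ of the characteristic polynomial. Up to sign and a fixed shift, they act by the elementary symmetric functions of the infinitesimal character. Their eigenvalues are therefore $O(C_\infty)$. Each of their monomials has at most one factor from the last row, and this property survives reordering, because $\mathfrak p$ is a subalgebra.

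Filter $\mathrm U(\mathfrak g)$ by giving $\mathsf E_{ij}$ the degree $1+i-j$. Commutators lower the degree, and $\mathsf C_k$ has degree at most $k$. Order its monomials with the factors from $\mathfrak n$ first and the factor from the last row next. On evaluating at $1$, the factors from $\mathfrak n$ become the scalars $\mathrm d\psi$. We obtain
$$
(\mathsf C_kF)(1)=\sum_{j\geq m+1-k}(\mathsf E_{mj}\mathsf Y_{kj}F)(1)+(\mathsf Y_kF)(1),
$$
with $\mathsf Y_{kj},\mathsf Y_k\in\mathrm U(\mathfrak p)$ independent of $\sigma$. The part of degree $k$ is the $k$-th coefficient of the characteristic polynomial of a Hessenberg matrix with commuting entries. This shows that $\mathsf Y_{k,m+1-k}=\pm(2\pi i)^{k-1}$. Induction on $k$ now gives \eqref{cap}, with $\mathsf Z_j$ affine-linear in the eigenvalues of the $\mathsf C_k$.
\end{proof}

\noindent{\bf 4.2. Poisson summation.}
Let $c'=cM/q^m\in\Z_p^\times$. Let $\mathcal A_0$ be the set of $g\in P(\Q)\bs G(\A)$ with
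\begin{equation}\label{condv}
e_ng_{\rm fin}\in\widehat\Z^n,\qquad e_ng_p\equiv e_n\bmod\Delta,\qquad|e_ng_\infty|\ll X .
\end{equation}
Let $\mathcal A$ be the set of $g\in\mathcal A_0$ for which some column $w\in\Q^n$ satisfies
\begin{equation}\label{condw}
g_{\rm fin}^{-1}w\in\widehat\Z^n,\qquad g_p^{-1}w\equiv c'e_1^t\bmod E,\qquad|g_\infty^{-1}w|\ll DC^\eps .
\end{equation}

\begin{lemma}\label{support}
We have $B=B^\flat+B^\sharp$, where $B^\flat$ is supported on $\mathcal A$, $B^\sharp$ is supported on $\mathcal A_0$, and $\int|B^\sharp|^2\dd^*g\ll_A\nu C^{-A}$ for every $A>0$.
\end{lemma}

\begin{proof}
Write $\Xi_\infty=\Xi^\flat_\infty+\Xi^\sharp_\infty$, where $\widehat{\Xi}{}^\flat_\infty$ is a smooth truncation of $\widehat\Xi_\infty$ to $|x|\ll C_\infty C^\eps$. Both pieces are Schwartz functions with values in the smooth vectors. By Lemma \ref{local}(c) and Plancherel's theorem, $\int\|\Xi_\infty^\sharp(y)\|^2\dd y\ll_AC^{-A}$.

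Through Lemma \ref{local} and \eqref{fprime}, this splits $f'$, $f_0$, $f$ and $B$. The new series converge absolutely and locally uniformly. Indeed, for $g$ in a compact set only finitely many $\gamma\in\mathcal R(\Q)\bs P(\Q)$ have $\gamma g\in\mathcal R(\A)\mathcal K$. The sum over $\cN(\Q)\bs\mathcal R(\Q)$ is a rapidly convergent sum of Whittaker expansions, displayed in \eqref{poisson} below.

Both series are supported on $\mathcal A_0$, since $e_n\mathcal R=e_n$. By \eqref{parseval}, \eqref{RS} and \eqref{meas},
$$
\int|B^\sharp|^2\dd^*g\ll\nu NC^\eps\int_{\cN(\R)\bs G(\R)}|f_0^\sharp(g)|^2|\det g|\dd g
\ll\nu NC^\eps\int_{\R^m}\|\Xi_\infty^\sharp(y)\|^2\dd y .
$$
In the last step the factor $|\det h|^{n-m}$ from \eqref{fprime} cancels the modular character of $\mathcal R$. This proves the bound for $B^\sharp$.

Now suppose that $B^\flat(g)\neq0$. After translating $g$ by $P(\Q)$ we may assume that $g=uh\kappa$ as in \eqref{fprime}, and that $\sum f^\flat(\gamma g)\neq0$, where $\gamma$ runs over $\cN_m(\Q)\bs G_m(\Q)$. Let $x\in\A^m$ consist of the first $m$ entries of column $m+1$ of $u$. Put $\Xi=\Xi_\infty^\flat\prod_{v<\infty}\Xi_v$, and let $\Psi_W\in\widetilde\sigma$ be the cusp form with Whittaker function $W$. Group the $\gamma$ by their last row $y$ and apply Poisson summation, noting that $\Xi(0)=0$. Our sum is a multiple of
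\begin{equation}\label{poisson}
\sum_{y\in\Q^m}\psi(yx)\Psi_{\Xi(yh)}(h)=\frac1{|\det h|}\sum_{z\in\Q^m}\Psi_{\widehat\Xi(h^{-1}(x+z))}(h).
\end{equation}
Hence $x'=h^{-1}(x+z)$ lies in the support of $\widehat\Xi$ for some $z\in\Q^m$. Put
$$
w=M\Delta^{1-n}\begin{pmatrix}z\\-1\\0\end{pmatrix}\in\Q^n,\qquad\text{so that}\qquad
g^{-1}w=M\Delta^{1-n}\kappa^{-1}\begin{pmatrix}x'\\-1\\0\end{pmatrix}.
$$
At $\ell$ this vector is integral by Lemma \ref{local}(a). At $\infty$ its length is $\ll C^{1+\eps}/(X\Delta^{n-1})\ll DC^\eps$. At $p$ we have $\kappa_p^{-1}=k\bd$ with $k\equiv1\bmod\Delta$, so
$$
g_p^{-1}w=\frac M{q^m}\,k\,\big(q^mx'_1,\ q^m\Delta^{-1}x'_2,\ \dots,\ q^m\Delta^{1-m}x'_m,\ -q^m\Delta^{-m},\ 0,\dots,0\big)^t .
$$
By Lemma \ref{local}(b) and \eqref{div}, this is congruent to $c'e_1^t$ modulo $E$. Thus $g\in\mathcal A$.
\end{proof}

\section{Estimating $\cS(N)$--II}

Let $Z_1=Z_0/\|Z_0\|$. By Lemma \ref{cusp}, the integral of $|\varphi_{Z_1}|^2$ over $\mathcal A_0$ is $O(X^n)$. So Lemmas \ref{period} and \ref{support} and Cauchy's inequality give
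\begin{equation}\label{SM}
|\cS(N)|^2\ll NC^\eps\mathcal M+C^{-100},\qquad
\mathcal M=[K:I]\int_{\mathcal A}|\varphi_{Z_1}|^2\dd^*g .
\end{equation}
Put $\alpha=(6n-2)\theta_n$. Since $Q^nY\ll N$, Proposition \ref{P1} will follow from
\begin{equation}\label{goal}
\mathcal M\ll C^\eps Q^{n-\alpha}Y .
\end{equation}

\noindent{\bf 5.1. Averaging over $K$.}
Let $\mathscr H$ be the span of the vectors $Z_k=\pi_p(k)Z_1$, $k\in K$. It is fixed by $K(\Delta)$, so the induced model shows that $\dim\mathscr H\ll Y$. Define $\eta_g\in\mathscr H$ by $\varphi_Z(g)=\langle Z,\eta_g\rangle$ for $Z\in\mathscr H$. Then $\|\eta_g\|^2=\sum_Z|\varphi_Z(g)|^2$, where $Z$ runs over an orthonormal basis of $\mathscr H$.

For $k\in K$ put $v(k)=e_nk^{-1}$ and $w(k)=ke_1^t$. Modulo $\Delta$ these depend only on $kI$. For a row $v$ and a column $w$ over $\Z_p$, let $\Pi_{v,w}$ be the orthogonal projection onto
$$
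\mathscr H_{v,w}=\mathrm{span}\{Z_k:v(k)\equiv v,\ w(k)\equiv w\bmod E\}.
$$

The $Z_k$ with $k\in K/I$ and $v(k)$ fixed modulo $\Delta$ are orthonormal. To see this, note that two such cosets have representatives $k$ and $kh$ with $h\in K\cap P$. By Lemma \ref{howe}, the restriction of $Z_1$ to $P$ is supported on $\cN\bd^{-1}(I\cap P)$. This set meets its right translate by $h^{-1}$ only if $h\in I$, because $\cN\cap K\subset I$.

Let $\mathscr V_g$ be the set of rows $vg_p$, where $v\in\Q^n$, $vg_{\rm fin}\in\widehat\Z^n$ and $|vg_\infty|\ll X$. Let $\mathscr W_g$ be the set of columns $c'^{-1}g_p^{-1}w$, where $w\in\Q^n$ satisfies the first and third conditions in \eqref{condw}. In the definition of $\mathcal M$, fold the integral to $G(\Q)\bs G(\A)$, replace $g$ by $gk$, and average over $k\in K$. This gives
$$
\mathcal M\leq\int_{G(\Q)\bs G(\A)}\mathcal T(g)\dd^*g,\qquad
\mathcal T(g)=\sum_{v\in\mathscr V_g}\ \sum_{\substack{k\in K/I,\ v(k)\equiv v\bmod\Delta\\ w(k)\in\mathscr W_g+E\Z_p^n}}|\langle Z_k,\eta_g\rangle|^2 .
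$$
Bessel's inequality yields the two bounds
\begin{equation}\label{two}
\mathcal T(g)\leq\#\mathscr V_g\,\|\eta_g\|^2,\qquad
\mathcal T(g)\leq\sum_{v\in\mathscr V_g}\sum_{w\in\mathscr W_g}\|\Pi_{v,w}\eta_g\|^2 .
\end{equation}
The saving comes from the following uncertainty principle, which is proved in Section 5.3.

\begin{lemma}\label{UP}
Let $\mathscr V$ be a set of rows over $\Z_p$ with at most $R_1$ elements in each class modulo $Q$. Let $\mathscr W$ be a set of columns with at most $R_2$ elements in each class modulo $D$. Then
$$
\Big\|\sum_{v\in\mathscr V}\sum_{w\in\mathscr W}\Pi_{v,w}\Big\|\ll R_1R_2\,Q^{n-\alpha}\log Q .
$$
\end{lemma}

\noindent{\bf 5.2. Bounding $\mathcal M$.}
Let $\lambda_1\leq\dots\leq\lambda_n$ be the successive minima of $\Lambda_g$. Their product is $\asymp1$ on the support of $\mathrm d^*g$, and the minima of $\Lambda_g^*$ are $\asymp\lambda_i^{-1}$. So the number of points in the unit ball is, for both lattices,
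$$
\asymp\Theta(g):=\prod_i\max\{1,\lambda_i^{-1}\}\asymp\prod_i\max\{1,\lambda_i\}.
$$
Two elements of $\mathscr V_g$ that are congruent modulo $Q$ come from points of $\Lambda_g$ whose difference lies in $Q\Lambda_g$. The same holds for $\mathscr W_g$, $D$ and $\Lambda_g^*$. Since $X\ll QC^\eps$, we may take $R_1,R_2\ll C^\eps\Theta(g)$. By \eqref{two} and Lemma \ref{UP},
$$
\mathcal T(g)\ll C^\eps Q^n\min\{\Theta(g),Q^{-\alpha}\Theta(g)^2\}\,\|\eta_g\|^2 .
$$
Let $H(g)=\max\{1,\lambda_1^{-1},\lambda_n\}$. Then $\Theta(g)^2\asymp\prod_i\max\{\lambda_i,\lambda_i^{-1}\}\leq H(g)^n$. If $H(g)\geq H\geq1$, then $\Lambda_g$ or $\Lambda_g^*$ has a nonzero vector of length $O(1/H)$. Summing Lemma \ref{cusp} over a basis of $\mathscr H$, we get
$$
\int_{H(g)\geq H}\|\eta_g\|^2\dd^*g\ll YH^{-n}.
$$
Therefore
$$
\mathcal M\ll C^\eps Q^nY\sum_{H\geq1\ \mathrm{dyadic}}\min\{H^{-n/2},Q^{-\alpha}\}\ll C^\eps Q^{n-\alpha}Y .
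$$
This is \eqref{goal}, and Proposition \ref{P1} follows.

\medskip
\noindent{\bf 5.3. Proof of Lemma \ref{UP}.}
Let $T$ be the lower shift matrix, with $T_{i+1,i}=1$ and all other entries zero, and let $S=T^t$.

\medskip
{\it Step 1: localization.}
The group $K(E)/K(\Delta)$ is abelian. Hence $\mathscr H=\bigoplus_\xi\mathscr H^\xi$, where $\xi$ runs over matrices modulo $D$ and $1+Ex$ acts on $\mathscr H^\xi$ by $\psi(\tr(x\xi)/D)$. Write $Z^\xi$ for the component of $Z$ in $\mathscr H^\xi$. The group $K(D)$ preserves each $\mathscr H^\xi$, and
\begin{equation}\label{centre}
1+D^2x\ \text{ acts on }\mathscr H^\xi\text{ by }\ \psi(\tr(x\xi)/Q).
\end{equation}
Each $\mathscr H_{v,w}$ is $K(E)$-stable, so it is the sum of its components $\mathscr H^\xi_{v,w}$. It is therefore enough to bound our operator on a single $\mathscr H^\xi$.

Suppose that $Z_k^\xi\neq0$. Then the character $\xi'=k^{-1}\xi k$ occurs in $Z_1$. Since $\cN\cap K(E)$ acts on $Z_1$ through $\psi_\Delta$, the matrix $\xi'-T$ is upper triangular modulo $D$. Since $\pi_p$ is unramified, Lemma \ref{chars} gives $\xi'^n\equiv0$. So the matrix $u$ with rows $e_n\xi'^{\,n-1},\dots,e_n\xi',e_n$ is upper unipotent modulo $D$, and $u\xi'u^{-1}\equiv T$. Lift $u$ to $\cN(\Z_p)$. Replacing $k$ by $ku^{-1}$ changes neither $kI$ nor $v(k)$ nor $w(k)$. Thus we may always assume that
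\begin{equation}\label{normal}
\xi\equiv kTk^{-1}\bmod D .
\end{equation}
The rows of $k^{-1}$ are then $v(k)\xi^{n-1},\dots,v(k)\xi,v(k)$ modulo $D$. So $\xi$ and $v(k)$ determine $k$ modulo $D$. In particular, for each $v$ there are at most $R_2$ elements $w\in\mathscr W$ with $\mathscr H^\xi_{v,w}\neq0$.

\medskip
{\it Step 2: each $\mathscr H_{v,w}^\xi$ lies in a joint eigenspace.}
Let $\mathfrak s$ be the $\Z_p$-span of $S,\dots,S^{n-1}$. A direct computation gives
\begin{equation}\label{comm}
[T,S^i]=\mathsf E_{n+1-i,n}-\mathsf E_{1,i}\qquad(1\leq i\leq n-1).
\end{equation}
Fix one $k$ satisfying \eqref{normal} with $v(k)\equiv v$ and $w(k)\equiv w\bmod E$. We claim that for each $x\in\mathfrak s$, the element $k(1+Dx)k^{-1}$ acts on $\mathscr H^\xi_{v,w}$ by a scalar.

That space is spanned by vectors $Z_{k_1}^\xi=\pi_p(k_1)Z_1^T$, with $k_1$ subject to the same conditions as $k$. By Step 1 we have $k_1=k(1+Dy)$. The conditions on $v(k_1)$ and $w(k_1)$ say that the last row and the first column of $y$ vanish modulo $Q$. Since $\Delta\mid D^3$,
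$$
k_1^{-1}k(1+Dx)k^{-1}k_1\equiv(1+D^2[x,y])(1+Dx)\bmod\Delta .
$$
The second factor lies in $I\cap K(D)$, and acts on $Z_1^T$ by $\psi_\Delta(1+Dx)$. By \eqref{centre}, the first factor acts by $\psi(\tr(y[T,x])/Q)$, which equals $1$ by \eqref{comm}. The result does not depend on $k_1$, and the claim follows.

\medskip
{\it Step 3: the angle between two of these spaces.}
Let $(v',w')$ be a second pair, with matrix $k'$, and put $u=k^{-1}k'$. By \eqref{centre}, the commutator of $k(1+Dx)k^{-1}$ and $k'(1+Dx')k'^{-1}$ acts on $\mathscr H^\xi$ by $\psi(\Omega(x,x')/Q)$, where
$$
\Omega(x,x')=\tr\big([T,x]\,ux'u^{-1}\big).
$$
Regard $\Omega$ as a linear map from $\mathfrak s/Q\mathfrak s$ to its dual. Let $Z\in\mathscr H^\xi_{v,w}$ and $Z'\in\mathscr H^\xi_{v',w'}$ be unit vectors. The translates of $Z$ by the elements $k'(1+Dx')k'^{-1}$ are joint eigenvectors of the elements $k(1+Dx)k^{-1}$, and $\#\im\Omega$ different systems of eigenvalues occur. So there are $\#\im\Omega$ mutually orthogonal translates. By Step 2, each has inner product with $Z'$ of modulus $|\langle Z,Z'\rangle|$. Bessel's inequality gives
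\begin{equation}\label{angle}
\|\Pi_{v,w}\Pi_{v',w'}|_{\mathscr H^\xi}\|\leq(\#\im\Omega)^{-1/2}.
\end{equation}

Put $h=\lfloor n/2\rfloor$ and $\mathfrak a=(\Z/Q\Z)^n\xi^{n-h}$. This is a group of $Q^h$ rows, and it depends only on $\xi$. We compute $\Omega$ when $v'-v\in\mathfrak a$ modulo $Q$. By \eqref{normal}, $u$ commutes with $T$ modulo $Q$, so it is a polynomial in $T$. Since $v'\equiv e_nu^{-1}k^{-1}$, our assumption means that
$$
u\equiv1+a,\qquad u^{-1}\equiv1-a,\qquad a=\sum_{n-h\leq i\leq n-1}a_iT^i .
$$
For fixed $v$, the matrix $a$ determines $v'$ modulo $Q$. Set $a_i=0$ for all other $i$. By \eqref{comm},
$$
\Omega(S^i,S^j)=(uS^ju^{-1})_{n,n+1-i}-(uS^ju^{-1})_{i,1}.
$$
The terms linear in $a$ contribute $a_{i+j-1}$ to the first entry and $-a_{i+j-1}$ to the second. The quadratic term contributes $-\sum_{l=j}^{n-1}a_la_{i+j-1-l}$ to both. Hence
$$
\Omega(S^i,S^j)\equiv2a_{i+j-1}\bmod Q .
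$$
Put $r=n-1$. After reversing the order of the rows, this is the matrix of multiplication by $2F$ on $(\Z/Q\Z)[z]/(z^r)$, where
$$
F(z)=\sum_{0\leq d<h}F_dz^d,\qquad F_d=a_{n-1-d}.
$$
Let $\iota(F)$ be the size of the image of multiplication by $F$. Then $\#\im\Omega\geq2^{-r}\iota(F)$.

For orthogonal projections $\Pi_j$, the Schur test applied to their Gram matrix gives $\|\sum_j\Pi_j\|\leq\max_j\sum_{j'}\|\Pi_j\Pi_{j'}\|$. We split $\mathscr V$ according to the $Q^{n-h}$ cosets of $\mathfrak a$, and use this inequality with \eqref{angle} on each coset. The norm of our operator on $\mathscr H^\xi$ is then
\begin{equation}\label{avg}
\ll R_1R_2\,Q^{n-h}\sum_{F\bmod Q}\iota(F)^{-1/2}=R_1R_2\,Q^n\int_{\Z_p^h}\iota(F)^{-1/2}\dd F .
\end{equation}

\medskip
{\it Step 4: the average over $F$.}
Put $|F|=\max_d|F_d|_pQ^{-d/r}$. We first show that
\begin{equation}\label{image}
\iota(F)\geq(Q|F|)^r .
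\end{equation}
Assume $F\neq0$. In the ring of integers $\mathcal O$ of a large finite extension of $\Q_p$, choose $\varpi$ with $|\varpi|_p=Q^{-1/r}$ and $|F(\varpi\zeta)|_p=|F|$ for every $r$-th root of unity $\zeta$. This is possible because only finitely many residue classes have to be avoided. The cokernel of multiplication by $F$ is $\Z_p[z]/(F,z^r,Q)$. After tensoring with $\mathcal O$, it becomes a quotient of $\mathcal O[z]/(F,z^r-\varpi^r)$. Its size is therefore at most $\prod_\zeta|F(\varpi\zeta)|_p^{-1}=|F|^{-r}$, which proves \eqref{image}.

Take $b_d=1$ for $0\leq d<h$, except that $b_{h-1}=1/2$ when $n$ is even. Then $\sum_db_d=r/2$. For $0\leq s\leq1$, the set of $F$ with $|F|\leq Q^{-s}$ has measure at most
$$
\prod_{0\leq d<h}\min\{1,Q^{d/r-s}\}\leq\prod_{0\leq d<h}Q^{b_d(d/r-s)}=Q^{-sr/2+\sum_ddb_d/r}.
$$
Split the range $Q^{-1}<|F|\leq1$ dyadically and use \eqref{image} there. In the range $|F|\leq Q^{-1}$, use $\iota(F)\geq1$. This gives
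$$
\int_{\Z_p^h}\iota(F)^{-1/2}\dd F\ll Q^{-r/2+\sum_ddb_d/r}\log Q .
$$
Finally, $\sum_ddb_d$ equals $r(r-2)/8$ for odd $n$ and $(r-1)^2/8$ for even $n$. So $r/2-\sum_ddb_d/r$ equals
$$
\frac{3n-1}8\quad(n\text{ odd}),\qquad\frac{3n-1}8-\frac1{8(n-1)}\quad(n\text{ even}).
$$
By \eqref{theta} this is $(6n-2)\theta_n=\alpha$. In view of \eqref{avg}, Lemma \ref{UP} is proved, and with it Theorems \ref{T1} and \ref{T2}.

\end{document}
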